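\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2cm,2cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{\textsc{On Cheeger constants of locally homogeneous spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large regular graphs (Bollob\'as) and hyperbolic surfaces of large genus (Budzinski--Curien--Petri) have a smaller Cheeger constant than their universal cover. We prove that this gap is universal and we find its optimal size. For every homogeneous Riemannian manifold and every vertex-transitive graph $X$, quotients of large finite volume have Cheeger constant asymptotically at most $\log 2 \approx 0.69$ times that of $X$. The constant $\log 2$ cannot be lowered: it is approached by Ramanujan complexes and by explicit Cayley graphs of special linear groups. The upper bound uses a Poisson Boolean model, and its optimality comes from a sharp inequality for Boolean functions with small influences.
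\end{abstract}

\section{Introduction}
Let $M$ be a Riemannian manifold or a graph. For $A \subset M$ we set $h^*(A)=|\partial A|/|A|$, where $|A|$ is the volume (the number of vertices) of $A$ and $|\partial A|$ is its perimeter (the number of edges leaving it). The \emph{Cheeger constant} of $M$ is
\[ h(M)=\inf\left\{h^*(A) \,\middle|\, 0<|A|\leq |M|/2\right\}, \]
with $A$ bounded if $|M|=\infty$. We call $X$ a \emph{homogeneous space} if it is a connected Riemannian manifold, or a connected locally finite graph, which has infinite volume and a transitive group of isometries. A \emph{quotient} of $X$ is a space $\Lambda\backslash X$, where $\Lambda$ is a discrete group of isometries acting freely (multiple edges are kept). Finally, let
\[ J(v)=J(1-v)=(1-v)\log\frac{1}{1-v} \qquad \text{for } 0\leq v\leq \tfrac12 . \]

\begin{theorem}\label{thm:gap}
Let $X$ be a homogeneous space and let $(M_n)$ be quotients of $X$ of finite volume, with $|M_n|\to\infty$. Then
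\[ \limsup_{n\to\infty} h(M_n)\leq \log 2\cdot h(X). \]
Moreover, for every $v\in(0,1)$ there are sets $A_n\subset M_n$ with $|A_n|/|M_n|\to v$ and $\limsup |\partial A_n|/|M_n|\leq J(v)\,h(X)$. If $X$ is a graph, the same holds for all finite graphs $M_n$ of uniformly bounded degree which converge to $X$ in the sense of Benjamini--Schramm.
\end{theorem}

This covers all locally symmetric spaces of noncompact type, with or without cusps and with no assumption on the injectivity radius. For instance, hyperbolic $d$-manifolds of large volume satisfy $h\leq (d-1)\log 2+o(1)$, whereas $h(\mathbb{H}^d)=d-1$. It also covers all Cayley graphs: along a sofic approximation of an infinite finitely generated group, the Cheeger constants converge to that of the group if and only if the group is amenable. On the spectral side, Cheeger's lower bound $h(M_n)^2/4$ for the spectral gap is asymptotically at most $(\log 2)^2<\frac12$ times the bottom of the spectrum of $X$.

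The known bounds for regular trees and for the hyperbolic plane have ratios $\frac12$ and $\frac2\pi$, so one might expect $\log 2$ to be an artifact of the proof. Our main result is that it is the true constant, and that the whole function $J$ is optimal.

\begin{theorem}\label{thm:sharp}
For every $\eps>0$ there are an infinite Cayley graph $X$ with $h(X)>0$, and finite Cayley graphs $M_n$ which are quotients of $X$ and converge to $X$, with the following properties.
\begin{enumerate}
\item[(i)] Every $A\subset M_n$ satisfies $|\partial A|/|M_n|\geq(1-\eps)\,J\big(|A|/|M_n|\big)\,h(X)$. In particular,
\[ h(M_n)\geq(1-\eps)\log 2\cdot h(X). \]
\item[(ii)] There is $\rho>0$ such that every partition of $M_n$ into parts $C_j$ with $|C_j|\leq\rho|M_n|$ satisfies $\sum_j|\partial C_j|\geq(2-\eps)\,h(X)\,|M_n|$.
\end{enumerate}
\end{theorem}

The same argument determines the largest Cheeger constant for the non-Archimedean analogs of locally symmetric spaces, when the rank and the residue field are large. Let $X_{m,q}$ be the graph whose vertices are the chambers of the Bruhat--Tits building of $\mathrm{PGL}_m(\F_q(\!(t)\!))$, two chambers being adjacent when they share a face of codimension one.

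\begin{theorem}\label{thm:building}
Let $\eps>0$. If $m$ is large enough, and $q$ is an odd prime power which is large enough in terms of $m$ and $\eps$, then the finite quotients $M$ of $X_{m,q}$ satisfy
\[ (\log2-\eps)\,q\ \leq\ \limsup_{|M|\to\infty}h(M)\ \leq\ \log 2\cdot h(X_{m,q})\ \leq\ \log 2\cdot q. \]
\end{theorem}

Our extremal examples are graphs. We do not claim that $\log 2$ is optimal among manifolds alone, and we do not determine the best constant for hyperbolic surfaces, for which the bound $2/\pi$ of \cite{BCP} is smaller than ours.

\section{Context and sketch of proof}
We first recall how the earlier gaps were obtained, and why that method cannot give a universal one.

\subsection{Warm-up: tiling and coloring}
Suppose that $M$ is cut into regions $C_j$, each much smaller than $M$, with $\sum_j|\partial C_j|=\kappa|M|$. Keep each region independently with probability $\frac12$. The resulting set has about half of the volume, and on average half of the walls lie in its boundary, so $h(M)\lesssim\kappa/2$. Random colorings go back to Bollob\'as \cite{Bollobas} and Alon \cite{Alon} for $d$-regular graphs, where one can take $\kappa$ close to the Cheeger constant $d-2$ of the tree. For hyperbolic surfaces, Brooks and Zuk \cite{BZ} considered hypothetical decompositions with $\kappa$ close to $1$. Budzinski, Curien and Petri \cite{BCP} reached $\kappa=4/\pi$ with Poisson--Voronoi tessellations of small intensity. The limiting tessellations are studied in \cite{DCELU,FMW}.

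This method gives a gap only if $\kappa<2h(X)$. In a general homogeneous space there is a way to get arbitrarily close to $\kappa=2h(X)$: throw random copies of a nearly optimal set one after the other, and give each point to the first copy which covers it. This is the idea behind the foams of \cite{KORW,AK}. By Theorem \ref{thm:sharp}(ii), the factor $2$ cannot be improved in general, whatever tessellation is used.

\subsection{Covering instead of tiling}
To prove Theorem \ref{thm:gap} we throw the same random copies, but we stop early and keep their union. This is the classical \emph{Boolean model} of stochastic geometry \cite{LP}. Let $F\subset X$ be such that $h^*(F)$ is close to $h(X)$, and choose the intensity so that each point is covered $\lambda$ times on average. The union has density $v=1-\mathrm{e}^{-\lambda}$. The copies have total perimeter $\lambda h^*(F)$ per unit of volume, and a given boundary point avoids all the other copies with probability $\mathrm{e}^{-\lambda}$. For $v\leq\frac12$ we have $\lambda \mathrm{e}^{-\lambda}=J(v)$, and $v=\frac12$ corresponds to $\lambda=\log 2$.

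\subsection{Functions with small influences}
Most of the work goes into the lower bound. The spectral inequality $h\geq\lambda_1/2$ for graphs cannot give a ratio larger than $\frac12$, so we need spaces in which all sets can be controlled more precisely. We use high-dimensional expanders, whose chambers are known to behave like the points of a product space \cite{BHKL,GLL}.

Let $f$ be a $\{0,1\}$-valued function on a product of $m$ finite probability spaces. The \emph{influence} $I_i(f)$ is the expected variance of $f$ given all coordinates but the $i$-th, and $\sum_i I_i(f)$ plays the role of the perimeter. Suppose that $\E f=\frac12$. A function of one coordinate has $\sum_i I_i=\frac14$, which corresponds to tiling and coloring. The intersection of $m$ independent events of probability $2^{-1/m}$ has $\sum_i I_i=\frac m2(1-2^{-1/m})\to J(\frac12)$, which corresponds to the Boolean model. In our quotients, a symmetry which rotates the coordinates makes all influences equal and excludes the first example. We show that the second one is then optimal.

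\begin{theorem}\label{thm:influence}
For every $\eta>0$ there is $\tau>0$ such that every $\{0,1\}$-valued function $f$ on a finite product of finite probability spaces with $\max_i I_i(f)\leq\tau$ satisfies
\[ \sum_i I_i(f)\geq(1-\eta)\,J(\E f). \]
\end{theorem}

For uniform bits, small influences force a large total influence \cite{KKL}. On general products they do not. The theorems of Bourgain \cite{Friedgut} and Hatami \cite{Hatami} describe the functions of bounded total influence, but without sharp constants (see \cite{BHKL,GLL,Hopkins} for related results on complexes). The closest sharp results we know are the isoperimetric inequality for biased bits \cite{KK} and, for fully symmetric functions, the work of Ahlswede--Katona \cite{AhK} and Harper \cite{Harper}.

The proof starts with a classical step, in the spirit of \cite{Bobkov,KK}: reveal the coordinates one at a time and follow $J$ of the conditional mean of $f$. This quantity starts at $J(\E f)$ and ends at $0$, so we would like step $i$ to lower it by at most $I_i$ on average. This is false. If the earlier coordinates have made coordinate $i$ decisive, the loss can be $2\log 2$ times the influence. We therefore also reveal the coordinates in the \emph{reverse} order. It is rare for the earlier coordinates to make $i$ decisive, and the later coordinates, which are independent of them, cannot detect that it happens. In the reverse order, this part of the influence only produces tiny moves of the conditional mean. For tiny moves the ratio is at most the jump of $J'$ at $\frac12$, which is $2-2\log 2$. The two ratios average to exactly $1$.

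\section{Proof}
We first fix notation for the two halves of the argument.

\subsection{Preliminaries}
\paragraph{Perimeter measures.}
On a manifold, the perimeter measure $\sigma_B$ of a set $B$ is the total variation measure of $\one_B$, see \cite{Maggi}. On a graph, all sets are open and $\sigma_B$ puts a unit mass at the outer endpoint of each edge leaving $B$. In both cases $\sigma_B$ has total mass $|\partial B|$, we have $\sigma_B(B)=0$ if $B$ is open, and $\sigma_{\cup B_k}\leq\sum_k\sigma_{B_k}$ for countable unions. In the definition of $h(X)$ one may restrict to bounded open sets with smooth boundary.

\paragraph{The function $J$.}
It is concave and $1$-Lipschitz on $[0,1]$. Its derivative drops at $\frac12$ by
\[ \alpha_0=2-2\log 2<1, \]
and $J''\geq-2$ elsewhere. Hence two slopes of $J$ taken in an interval of length $\ell$ differ by at most $\alpha_0+2\ell$. Since $-\log(u)/(1-u)$ decreases from $2\log 2$ to $1$ on $[\frac12,1)$, we have
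\begin{equation}\label{eq:J}
u(1-u)\leq J(u)\leq 2\log 2\cdot u(1-u) \qquad\text{for } u\in[0,1].
\end{equation}
By concavity, we also have $u\log 2\leq J(u)\leq u$ for $u\leq\frac12$.

\paragraph{Spread.}
Let $L$ be a finite set of labels and let $\Delta_L$ be the simplex of probability vectors on $L$, with the distance $d(x,y)=\frac12\|x-y\|_1$. We identify labels with vertices of $\Delta_L$, and $\Delta_{\{0,1\}}$ with $[0,1]$. The \emph{spread} of a random variable $U$ taking finitely many values in $\Delta_L$ is
\[ D(U)=\tfrac12\,\E\,d(U,U'), \]
where $U'$ is an independent copy of $U$. We write $D(U|\cF)$ for the spread of the conditional law given $\cF$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\E\,d(U,\E U)\leq 2D(U).
\end{equation}
If $U\in[0,1]$, then $D(U)=\int_0^1\P(U\leq t)\P(U>t)\,\mathrm{d}t$, which is a concave function of the law of $U$.

\paragraph{Approximate products.}
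A \emph{$\gamma$-product} is a finite probability space $\Omega$ with $\sigma$-fields $\cF_S$, indexed by and increasing in $S\subset[m]=\{1,\dots,m\}$, such that $\cF_\emptyset$ is trivial, $\cF_{[m]}$ contains all sets, and the conditional expectations $\E_S=\E[\,\cdot\,|\cF_S]$ satisfy
\[ \|\E_S\E_T-\E_{S\cap T}\|_{L^2\to L^2}\leq\gamma\qquad\text{for all } S,T\subset[m]. \]
A true product is a $\gamma$-product for every $\gamma>0$. For $f:\Omega\to L$ we set
\[ w_i(f)=D(f|\cF_{[m]\setminus\{i\}})\in[0,\tfrac12] \qquad\text{and}\qquad I_i(f)=\E\,w_i(f). \]
If $L=\{0,1\}$, then $w_i(f)$ is a conditional variance and we recover the influence defined above.

\subsection{Volume and perimeter estimates}
\begin{lemma}[Boolean model]\label{lem:boolean}
Let $M$ have finite volume, and let $\nu$ be a $\sigma$-finite measure on a measurable family of open sets $B\subset M$ of volume at most $b<|M|$. Assume that
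\[ \nu(\{B : x\in B\})=1 \ \text{ for all } x\in M, \qquad\text{and}\qquad \int|\partial B|\,\nu(\mathrm{d}B)\leq\kappa|M|. \]
Then for every $v\in(0,\frac12]$ there is a random set $A\subset M$ with
\[ \E|A|=v|M|,\qquad \var(|A|)\leq\tfrac14 b|M|,\qquad \E|\partial A|\leq\kappa J(v)|M|. \]
Consequently, $h(M)\leq \kappa\log 2\big/\big(1-\sqrt{b/|M|}\big)$.
\end{lemma}

\begin{proof}
Let $\lambda=-\log(1-v)$, let $(B_k)$ be a Poisson process with intensity $\lambda\nu$, and let $A=\bigcup_k B_k$. Every point avoids $A$ with probability $\mathrm{e}^{-\lambda}=1-v$. If $n(x,y)\in[0,1]$ is the $\nu$-measure of the sets containing both $x$ and $y$, then by convexity
\[ \mathrm{Cov}(\one_A(x),\one_A(y))=\mathrm{e}^{-2\lambda}\big(\mathrm{e}^{\lambda n(x,y)}-1\big)\leq v(1-v)\,n(x,y). \]
Since $\iint n=\int|B|^2\,\nu(\mathrm{d}B)\leq b|M|$, the variance bound follows. As $A$ is open,
\[ |\partial A|=\sigma_A(M\setminus A)\leq\sum_k\sigma_{B_k}\Big(M\setminus\bigcup_{j\neq k}B_j\Big). \]
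By the Mecke formula \cite[Theorem 4.1]{LP}, the expectation of the right-hand side is
\[ \lambda\int\nu(\mathrm{d}B)\int\sigma_B(\mathrm{d}x)\,\P(x\notin A)\leq\lambda \mathrm{e}^{-\lambda}\kappa|M|=\kappa J(v)|M|. \]
For the last claim, let $v=\frac12$ and take expectations in $h(M)\min(|A|,|M\setminus A|)\leq|\partial A|$. The minimum has mean at least $\frac12|M|-\frac12\sqrt{b|M|}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
Fix a nonempty bounded open set $F\subset X$, with smooth boundary if $X$ is a manifold. It is enough to check the assumptions of Lemma \ref{lem:boolean} on $M_n$ with $b=|F|$ and $\kappa=h^*(F)+o(1)$. The bound on $h(M_n)$ then follows by letting $h^*(F)\to h(X)$. The sets $A_n$ are given by the inequalities of Markov and Chebyshev and a diagonal argument, taking complements if $v>\frac12$.

\paragraph{Quotients.}
Let $M=\Lambda\backslash X$ have finite volume. The isometry group $G$ of $X$ has compact point stabilizers, so $\Lambda$ is a lattice in $G$ and $G$ is unimodular. We normalize its Haar measure so that the orbit maps send it to the volume of $X$. Since $\Lambda$ acts freely, $\Lambda\backslash G$ has mass $|M|$.

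For $g\in\Lambda\backslash G$ and $x\in M$, let $N_g(x)$ be the number of lifts of $x$ which lie in $gF$. The function $N_g$ has integral $|F|$ and total variation at most $|\partial F|$. Its level sets $B_{g,k}=\{N_g\geq k\}$, for $k\geq1$, are open and have volume at most $|F|$. By the coarea formula, $\sum_k|\partial B_{g,k}|\leq|\partial F|$. Moreover, if $\tilde x$ is a lift of $x$, then
\[ \int_{\Lambda\backslash G}\sum_{k\geq1}\one_{B_{g,k}}(x)\,\mathrm{d}g=\int_{\Lambda\backslash G}N_g(x)\,\mathrm{d}g=\int_G\one_F(g^{-1}\tilde x)\,\mathrm{d}g=|F|. \]
So $\nu=|F|^{-1}\int\sum_k\delta_{B_{g,k}}\,\mathrm{d}g$ satisfies the assumptions with $\kappa=h^*(F)$.

\paragraph{Benjamini--Schramm convergence.}
Call a vertex of $M_n$ \emph{$r$-good} if its ball of radius $r$ is isomorphic, as a rooted graph, to the ball $B_r(o)$ around a fixed vertex $o$ of $X$. Convergence means that, for each $r$, the proportion of $r$-good vertices tends to $1$. Choose $r$ such that $F\subset B_{r-1}(o)$. A \emph{chart} in a graph is a rooted isomorphism $\phi$ from $B_r(o)$ onto a ball of radius $r$. It satisfies $h^*(\phi(F))=h^*(F)$.

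By transitivity, every vertex of $X$ lies in $\phi(F)$ for the same number $N\geq1$ of charts in $X$. This count only depends on the ball of radius $2r$, so it is also $N$ at each $2r$-good vertex of $M_n$. We put a mass $1/N$ on $\phi(F)$ for each chart $\phi$ in $M_n$ with a $3r$-good center. These sets only contain $2r$-good vertices, so every vertex is covered with total mass at most $1$, with equality at $4r$-good vertices. We complete the masses to $1$ with singletons, which adds $o(|M_n|)$ to the total perimeter. \qed

\begin{remark}
Homogeneity cannot be weakened to cocompactness. Take a regular tree and large finite quotients of it, all with Cheeger constant at least $2$, and attach a leaf to every vertex. All the resulting graphs, finite or not, have Cheeger constant $1$.
\end{remark}

\subsection{Influence estimate}
We treat sets and partitions together, by means of a concave function $\Phi$ on $\Delta_L$ which vanishes at the vertices and of a constant $\alpha$. There are two cases:
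\begin{enumerate}
\item[(A)] $L=\{0,1\}$, $\Phi=J$ and $\alpha=\alpha_0$;
\item[(B)] $L$ is arbitrary, $\Phi(x)=\sqrt{a^2+1}-\sqrt{a^2+\|x\|_2^2}$ for a fixed $a>0$, and $\alpha=0$.
\end{enumerate}

\begin{proposition}[Influence estimate]\label{prop:influence}
In both cases, for every $\eta\in(0,\frac12]$ there is $\tau>0$, depending only on $\eta$ and $a$, with the following property. If $\Omega$ is a $\gamma$-product and $f:\Omega\to L$ satisfies $\max_i I_i(f)\leq\tau$, then
\[ \Phi(\E f)\leq(1+2\eta)\sum_{i=1}^m I_i(f)+o(1). \]
Here $o(1)$ tends to $0$ as $\gamma\to0$ with $\eta,a,m,|L|$ fixed, uniformly in $\Omega$ and $f$.
\end{proposition}

Theorem \ref{thm:influence} is case (A) for a true product. The proof needs two lemmas.

\paragraph{The loss in one step.}
We write $G(U)=\Phi(\E U)-\E\,\Phi(U)$.

\begin{lemma}\label{lem:step}
In both cases, every $U$ satisfies
\begin{equation}\label{eq:big}
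G(U)\leq(2-\alpha)D(U).
\end{equation}
Moreover, for every $\eta>0$ there is $\eps>0$, depending only on $\eta$ and $a$, such that if $U,V$ are random variables in $\Delta_L$ with $D(U)\leq\eps$ and $d(U,V)\leq\eps$ everywhere, then
\begin{equation}\label{eq:small}
G(U)\leq(\alpha+\eta)D(U)+(1-\alpha)D(V).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $\eps\to0$. We set
\[ u=\E U,\qquad \delta=\eps^{1/3},\qquad \varphi=\E\big[d(U,u)\one_{d(U,u)>\delta}\big], \]
so that $\varphi\leq2D(U)$ by \eqref{eq:jensen}. Under the assumptions of \eqref{eq:small}, let $(U',V')$ be an independent copy of $(U,V)$. The event $d(U',u)\leq\sqrt\eps$ has probability at least $1-2\sqrt\eps$. If it occurs and $d(U,u)>\delta$, then
\[ d(V,V')\geq d(U,u)-3\sqrt\eps\geq(1-3\eps^{1/6})\,d(U,u). \]
The same holds on the disjoint event obtained by exchanging the two copies. Hence $D(V)\geq(1-o(1))\varphi$, and \eqref{eq:small} will follow from
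\begin{equation}\label{eq:far}
G(U)\leq(\alpha+o(1))D(U)+(1-\alpha)\varphi \qquad\text{whenever } D(U)\leq\eps.
\end{equation}
We will use the gap between $\Phi$ and its tangent at $y$,
\[ \beta(x,y)=\Phi(y)+\Phi'(y)\cdot(x-y)-\Phi(x)\geq0, \]
where $J'(\frac12)$ stands for the right derivative. By concavity, $G(U)\leq\E\,\beta(U,y)$ for every $y$, with equality for $y=u$.

\medskip\noindent\emph{Case (A).} We first check that
\begin{equation}\label{eq:tangent}
\beta(x,y)\leq|x-y|.
\end{equation}
By symmetry we may assume $y\geq\frac12$, and then $\beta(x,y)=y-x-x\log y-J(x)$. If $\frac12\leq x\leq y$, we have $J(x)=-x\log x\geq-x\log y$. If $x<\frac12$, we have $J(x)\geq x\log2\geq-x\log y$. If $x>y$, then $\beta(x,y)=x\log(x/y)-(x-y)\leq(x-y)^2/y\leq x-y$. This proves \eqref{eq:tangent}.

Next, suppose that $U$ takes only two values $x_-<u<x_+$. A direct computation gives
\[ G(U)=D(U)\left(\frac{J(u)-J(x_-)}{u-x_-}-\frac{J(x_+)-J(u)}{x_+-u}\right). \]
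By concavity and \eqref{eq:J}, the bracket is at most $\frac{J(u)}{u}+\frac{J(u)}{1-u}\leq2\log2=2-\alpha$. It is also at most $\alpha+2(x_+-x_-)$. Every finitely supported law is a mixture of laws with the same mean carried by at most two points. Along such mixtures $G$ is affine and $D$ is concave. This proves \eqref{eq:big}, and also that $G(W)\leq(\alpha+4\delta)D(W)$ if $W$ takes values in an interval of length $2\delta$.

We apply this to the point $W$ of $[u-\delta,u+\delta]$ closest to $U$. With $y=\E W$, we claim that for small $\delta$,
\[ \beta(U,y)-\beta(W,y)\leq(1+2\sqrt\delta)\,|U-W|. \]
If $|U-W|\geq\sqrt\delta$, this follows from \eqref{eq:tangent} and $|W-y|\leq2\delta$. Otherwise, the slope of $\beta(\cdot,y)$ between $W$ and $U$ is at most $\alpha+2(2\delta+\sqrt\delta)<1$ in absolute value. Writing $e=\E|U-W|\leq\varphi$, we deduce
\[ G(U)\leq\E\,\beta(U,y)\leq(\alpha+4\delta)D(W)+(1+2\sqrt\delta)\,e. \]
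Finally, $\P(|U-u|>\delta)\leq2\eps/\delta$, so
\[ D(U)-D(W)=\int_{|t-u|>\delta}\P(U\leq t)\P(U>t)\,\mathrm{d}t\geq(1-2\eps/\delta)\,e. \]
Since $e\leq\varphi\leq2D(U)$, the last two displays give \eqref{eq:far}.

\medskip\noindent\emph{Case (B).} We claim that $\beta(x,y)\leq\min(t,t^2/a)$, where $t=d(x,y)$. Let $n_x$ and $n_y$ be the Euclidean norms of the vectors $(a,x)$ and $(a,y)$. Let $s_x=\|(x-y)_+\|_2$ and $s_y=\|(y-x)_+\|_2$, so that $s_x\leq\min(t,n_x)$ and $s_y\leq\min(t,n_y)$. We have
\[ 2n_y\,\beta(x,y)=2n_xn_y-2(a^2+x\cdot y)=s_x^2+s_y^2-(n_x-n_y)^2. \]
As $n_y\geq a$, this gives $\beta(x,y)\leq t^2/a$. If $s_x\leq n_y$, the right-hand side is at most $2n_yt$. If $s_x>n_y$, it is at most $s_x^2+n_y^2-(s_x-n_y)^2=2n_ys_x\leq2n_yt$. This proves the claim. With \eqref{eq:jensen} we get $G(U)\leq2D(U)$ and $G(U)\leq\varphi+(2\delta/a)D(U)$, which are \eqref{eq:big} and \eqref{eq:far}.
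\end{proof}

\paragraph{Spread and influence.}
In a true product, averaging over some of the coordinates can only lower the spread in direction $i$. The second lemma extends this to approximate products.

\begin{lemma}\label{lem:contract}
Let $\Omega$ be a $\gamma$-product, $f:\Omega\to L$ and $i\notin S\subset[m]$. For every event $C\in\cF_S$,
\[ \E\big[\one_C\,D(\E_{S\cup\{i\}}f\,|\,\cF_S)\big]\leq\E\big[\one_C\,w_i(f)\big]+3|L|\sqrt\gamma. \]
\end{lemma}

\begin{proof}
The spread of a vector is half the sum of the spreads of its entries. So it is enough to prove the bound with error $6\sqrt\gamma$ for a real function $f$ with values in $\{0,1\}$. Let $T=S\cup\{i\}$, $R=[m]\setminus\{i\}$ and $U=\E_Tf$. Consider the random functions
\[ \psi_S(t)=\E_S[\mathrm{sgn}(t-U)]\qquad\text{and}\qquad\psi_R(t)=\E_R[\mathrm{sgn}(t-U)]. \]
By the symmetry between two conditionally independent samples, and because $\one_C\psi_S(U)$ is $\cF_T$-measurable,
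\[ \E[\one_C\,D(U|\cF_S)]=\E[\one_C\,U\,\psi_S(U)]=\E[\one_C\,f\,\psi_S(U)]. \]
Similarly, if $(f',U')$ is a conditionally independent copy of $(f,U)$ given $\cF_R$, then
\[ \E[\one_C\,f\,\psi_R(U)]=\tfrac12\,\E[\one_C\,(f-f')\,\mathrm{sgn}(U-U')]\leq\E[\one_C\,w_i(f)]. \]
We have $|\psi_S-\psi_R|\leq2K$, where $K$ is the uniform distance between the conditional distribution functions of $U$ given $\cF_S$ and given $\cF_R$. It remains to show that $\E K\leq3\sqrt\gamma$.

Let $N=\lceil\gamma^{-1/2}\rceil$ and, for $1\leq j<N$, let $t_j$ be the $j/N$-quantile of $U$ given $\cF_S$. By monotonicity, as in the proof of the Glivenko--Cantelli theorem,
\[ K\leq\frac1N+\sum_{j=1}^{N-1}\Big(\big|(\E_R-\E_S)\one_{U\leq t_j}\big|+\big|(\E_R-\E_S)\one_{U<t_j}\big|\Big). \]
These indicators are $\cF_T$-measurable and $R\cap T=S$, so each absolute value has mean at most $\gamma$. Thus $\E K\leq1/N+2(N-1)\gamma\leq3\sqrt\gamma$.
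\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:influence}]
Take $\eps$ from Lemma \ref{lem:step} and set $\tau=\eta\eps^2$. From now on $o(1)$ refers to $\gamma\to0$. Fix $i$, abbreviate $w=w_i(f)$ and $I_i=I_i(f)$, and let
\[ S=\{1,\dots,i-1\},\qquad S'=\{i+1,\dots,m\},\qquad U=\E_{S\cup\{i\}}f,\qquad U'=\E_{S'\cup\{i\}}f. \]
The mean losses at coordinate $i$ in the two orders are
\[ G_i=\E\,\Phi(\E_Sf)-\E\,\Phi(U)\qquad\text{and}\qquad G_i'=\E\,\Phi(\E_{S'}f)-\E\,\Phi(U'). \]
Since $\Phi(f)=0$, both sums telescope:
\begin{equation}\label{eq:telescope}
\sum_{i=1}^m G_i=\sum_{i=1}^m G_i'=\Phi(\E f).
\end{equation}

Consider the events on which coordinate $i$ has become decisive,
\[ Z=\{D(U|\cF_S)>\eps\}\in\cF_S\qquad\text{and}\qquad Z'=\{D(U'|\cF_{S'})>\eps\}\in\cF_{S'}. \]
By Lemma \ref{lem:contract} and Markov's inequality, each has probability at most $I_i/\eps+o(1)\leq\eps/2+o(1)$. Since $S\cup\{i\}$ and $S'$ are disjoint, we have $\|\E_{S\cup\{i\}}\one_{Z'}-\P(Z')\|_2\leq\gamma$. It follows that
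\begin{equation}\label{eq:rare}
\P(Z\cap Z')\leq(I_i/\eps)^2+o(1)\leq\eta I_i+o(1)\qquad\text{and}\qquad\P\big(\E_{S\cup\{i\}}\one_{Z'}>\eps\big)=o(1).
\end{equation}

Let $\tilde f$ be equal to $f$ outside $Z'$ and to a fixed label on $Z'$. As $Z'\in\cF_{[m]\setminus\{i\}}$, we have $w_i(\tilde f)=w\one_{Z'^c}$. The variable $\tilde U=\E_{S\cup\{i\}}\tilde f$ satisfies $d(U,\tilde U)\leq\E_{S\cup\{i\}}\one_{Z'}$. We set $V=\tilde U$ where $d(U,\tilde U)\leq\eps$, and $V=U$ elsewhere. Then $d(U,V)\leq\eps$ everywhere, and $\P(V\neq\tilde U)=o(1)$ by \eqref{eq:rare}. Lemma \ref{lem:contract} applied to $\tilde f$ therefore gives
\[ \E\big[\one_{Z^c}\,D(V|\cF_S)\big]\leq\E\big[w\one_{Z^c}\one_{Z'^c}\big]+o(1). \]

We now apply Lemma \ref{lem:step} on each atom of $\cF_S$, using \eqref{eq:big} inside $Z$ and \eqref{eq:small} outside. With Lemma \ref{lem:contract} for $C=Z$ and $C=Z^c$, this yields
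\[ G_i\leq\E\Big[w\Big((2-\alpha)\one_Z+\alpha\one_{Z^c}+(1-\alpha)\one_{Z^c}\one_{Z'^c}\Big)\Big]+\eta I_i+o(1). \]
The same bound holds for $G_i'$ with $Z$ and $Z'$ exchanged. When we add the two, the coefficient of $w$ is $1+1=2$ if neither event occurs, $(2-\alpha)+\alpha=2$ if exactly one occurs, and at most $4$ if both do. Since $w\leq\frac12$, we get from \eqref{eq:rare} that
\[ G_i+G_i'\leq(2+2\eta)I_i+\P(Z\cap Z')+o(1)\leq(2+3\eta)I_i+o(1). \]
Summing over $i$ and using \eqref{eq:telescope} completes the proof.
\end{proof}

\subsection{Almost commuting averages}
Let $\Omega$ be a finite set with the uniform measure and with $m$ partitions, and let $P_i$ be the operator which averages over the classes of the $i$-th partition. For $K\subset[m]$, let $P_K$ be the orthogonal projection onto the functions fixed by all $P_i$ with $i\in K$. It is a conditional expectation, and we define $\cF_S$ by $\E_S=P_{[m]\setminus S}$. We say that $\Omega$ is an \emph{$(m,\theta)$-system} if $P_{[m]}=\E$ and
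\[ \|P_iP_j-P_{\{i,j\}}\|\leq\theta\qquad\text{for all } i\neq j. \]
The next lemma is a form of a known local-to-global principle, see \cite{DJ,EJ,GLL}. We include its short proof.

\begin{lemma}\label{lem:local}
If $m\theta\leq\frac12$, an $(m,\theta)$-system is a $24m^2\theta$-product, and every $\{0,1\}$-valued $f$ satisfies $\sum_iI_i(f)\geq(1-m\theta)\var(f)$.
\end{lemma}

\begin{proof}
Let $Q_i=1-P_i$ and $\cL_K=\sum_{i\in K}Q_i$. On the kernel of $P_{\{i,j\}}$ we have $\|P_i+P_j\|\leq1+\|P_iP_j\|\leq1+\theta$. Hence $(Q_i+Q_j)^2\geq(1-\theta)(Q_i+Q_j)$, that is, $Q_iQ_j+Q_jQ_i\geq-\theta(Q_i+Q_j)$. Summing over pairs gives $\cL_K^2\geq(1-m\theta)\cL_K$, so
\begin{equation}\label{eq:spectral}
\cL_K\geq(1-m\theta)(1-P_K).
\end{equation}
For $K=[m]$ this is the second claim, because $I_i(f)=\langle f,Q_if\rangle$.

Let $\Pi$ be a product of at most $2m$ of the $P_i$, whose set of indices is $K$. Commutators of the $P_i$ have norm at most $2\theta$. For $i\in K$, moving a factor $P_i$ to the left shows that $\|Q_i\Pi\|\leq4m\theta$. Thus $\|\cL_K\Pi\|\leq4m^2\theta$, and \eqref{eq:spectral} gives $\|\Pi-P_K\|=\|(1-P_K)\Pi\|\leq8m^2\theta$. Applying this to $\prod_{i\in K}P_i$, to $\prod_{i\in K'}P_i$ and to their product, we get $\|P_KP_{K'}-P_{K\cup K'}\|\leq24m^2\theta$.
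\end{proof}

We call $f:\Omega\to L$ \emph{cyclic} if it is invariant under a bijection of $\Omega$ which permutes the $m$ partitions in a single cycle.

\begin{proposition}\label{prop:cyclic}
For every $\eta\in(0,1)$ there is $\rho_0>0$ such that, if $m$ is large enough and $\theta$ is small enough in terms of $m$ and $\eta$, every cyclic function $f$ on an $(m,\theta)$-system has the following properties.
\begin{enumerate}
\item[(a)] If $f$ has values in $\{0,1\}$, then $\sum_iI_i(f)\geq(1-\eta)J(\E f)$.
\item[(b)] If $f$ takes each value with probability at most $\rho_0$, then $\sum_iI_i(f)\geq1-\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\sum_iI_i(f)\leq1$. The influences are equal, so each is at most $1/m$. By Lemma \ref{lem:local}, for large $m$ we can apply Proposition \ref{prop:influence} with $\eta/4$ in place of $\eta$, and its error term tends to $0$ with $\theta$.

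(a) By symmetry, assume $v=\E f\leq\frac12$. If $v\geq\eta/2$, then $J(v)\geq J(\eta/2)>0$ absorbs the error term, and case (A) gives the claim. If $v<\eta/2$ and $m\theta\leq\eta/2$, Lemma \ref{lem:local} gives $\sum_iI_i(f)\geq(1-\eta)v\geq(1-\eta)J(v)$.

(b) As long as two labels have probability at most $\rho_0$, we merge them. This keeps $f$ cyclic and does not increase the influences. We end with $|L|\leq1+1/\rho_0$ labels, each of probability at most $2\rho_0$. In case (B) we then have $\Phi(\E f)\geq1-a-\sqrt{2\rho_0}$, and it is enough to choose $a=\sqrt{2\rho_0}=\eta/8$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:building}}
We recall some standard facts about the building, see \cite[Section 4.1]{EGL}. Let $m\geq3$. Vertices have types in $\Z/m\Z$, each chamber has one vertex of each type, and each element of $\mathrm{PGL}_m$ shifts all types by a constant. The graph $X_{m,q}$ is connected and vertex-transitive. A face of codimension one lies in $q+1$ chambers. The link of a face of codimension two is a complete bipartite graph or the incidence graph of a projective plane of order $q$.

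The set $F$ of chambers containing a given vertex has $h^*(F)=q$. With Theorem \ref{thm:gap}, this gives the two upper bounds.

For the lower bound we use the non-partite Ramanujan complexes of Evra, Golubev and Lubotzky \cite[Theorem 1.2]{EGL}. For $m\geq3$ and $q$ odd, they give cocompact lattices $\Lambda<\mathrm{PGL}_m(\F_q(\!(t)\!))$ whose quotient complexes have arbitrarily large injectivity radius and chromatic number at least $\frac12q^{1/(2m)}$. The chromatic number is the least number of colors for the vertices such that no chamber is monochromatic. If $q$ is large, it exceeds $2$, and then some $r\in\Lambda$ shifts the types by $1$. Indeed, otherwise the types would be defined on the quotient modulo a divisor $k\geq2$ of $m$, and two colors would suffice.

Let $\Lambda_0$ be the type-preserving subgroup of $\Lambda$, which is normal, and let $\Omega=\Lambda_0\backslash X_{m,q}$. The $i$-th partition of $\Omega$ groups the chambers which share their face opposite to the vertex of type $i$. By connectedness, $P_{[m]}=\E$. The norm $\|P_iP_j-P_{\{i,j\}}\|$ is the second normalized eigenvalue of a link of codimension two, that is, $0$ or $\sqrt q/(q+1)$. So $\Omega$ is an $(m,q^{-1/2})$-system.

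A set $A$ of density $v\leq\frac12$ in $M=\Lambda\backslash X_{m,q}$ lifts to $\Omega$. The indicator $f$ of the lift is invariant under $r$, hence cyclic. A class containing $k$ chambers of the lift contributes $k(q+1-k)$ boundary edges. By Proposition \ref{prop:cyclic}(a), for $m$ and then $q$ large,
\[ \frac{|\partial A|}{|M|}=(q+1)\sum_iI_i(f)\geq(1-\eps)\,q\,J(v)\geq(1-\eps)\,q\log2\cdot v, \]
which proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
We use groups of elementary matrices of the kind considered by Ershov--Jaikin-Zapirain \cite{EJ} and Kaufman--Oppenheim \cite{KO}, and we include a rotation of the types in the generators. Fix $\eta\in(0,\frac12)$, a large odd integer $m$, and a prime $p$ so large that Proposition \ref{prop:cyclic} applies with $\theta=p^{-1/2}$.

\paragraph{The infinite graph.}
In $\mathrm{SL}_m(\F_p[t])$, with indices in $\Z/m\Z$, let $e_{ij}(x)$ be the elementary matrices and let
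\[ Y_i=\{e_{i,i+1}(ct) : c\in\F_p\}. \]
Let $R$ be the group of the $m$ cyclic permutation matrices, which have determinant $1$ since $m$ is odd. It permutes the $Y_i$ cyclically by conjugation. The set
\[ \Sigma=\{yr : y\in Y_i\setminus\{1\} \text{ for some } i,\ r\in R\} \]
is symmetric, is disjoint from $R$, and satisfies $R\Sigma R=\Sigma$. Its elements have a unique expression $yr$, as one sees by setting $t=0$. Let $\Gamma$ be the group generated by $\Sigma$, which contains $R$, and let $X$ be its Cayley graph, with edges $\{g,gs\}$ for $s\in\Sigma$.

The group $Y$ generated by $Y_1,\dots,Y_{m-1}$ is finite, since it consists of upper triangular matrices whose $(i,j)$ entry lies in $\F_p\,t^{j-i}$. A vertex $yr$ of $F=YR$ has set of neighbors $y\Sigma$, and only the generators built from $Y_m$ can lead out of $F$. Hence
\begin{equation}\label{eq:hX}
h(X)\leq m(p-1).
\end{equation}

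\paragraph{The finite quotients.}
The group generated by the $Y_i$ contains $e_{ij}(ct^\ell)$ whenever $i\neq j$, $\ell\geq1$ and $\ell\equiv j-i \pmod m$. This follows by induction on $\ell$ from $[e_{ik}(x),e_{kj}(x')]=e_{ij}(xx')$, taking $k=i+1$ and $x=ct$ if $j\neq i+1$, and $k=i+2$ and $x=ct^2$ otherwise.

Let $\zeta$ generate the multiplicative group of $\F_{p^n}$. For large $n$, the order of $\zeta^m$ exceeds $p^{n/2}$, so $\F_p[\zeta^m]=\F_{p^n}$. After evaluation at $t=\zeta$, the $Y_i$ therefore generate all elementary matrices, hence the whole group $H=\mathrm{SL}_m(\F_{p^n})$. Let $M_n$ be the Cayley graph of $H$ for the image of $\Sigma$. It is a quotient of $X$, which is thus infinite. Evaluation is injective on matrices of degree less than $n$, so $M_n$ converges to $X$. We keep the notation $Y_i,R,\Sigma$ for the images in $H$.

Equip $H$ with its partitions into cosets $gY_i$. We have just seen that $P_{[m]}=\E$. If $j\neq i\pm1$, then $Y_i$ and $Y_j$ commute and $P_iP_j=P_{\{i,j\}}$. The groups $Y_i$ and $Y_{i+1}$ generate a Heisenberg group of order $p^3$. In its one-dimensional representations, $P_iP_{i+1}=P_{\{i,i+1\}}$. In its other irreducible representations, realized on $\ell^2(\F_p)$, the two projections have ranges spanned by a Dirac mass and by a constant function, so their product has norm $p^{-1/2}$. Hence $H$ is an $(m,p^{-1/2})$-system.

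\paragraph{Counting edges.}
For $f:H\to L$, let $c(f)$ be the number of edges of $M_n$ whose endpoints have different labels. Independently in each coset $gR$, choose a uniform element and give its label to the whole coset. This defines a random function $f^*$, which is invariant under right multiplication by $R$ and therefore cyclic. No edge lies inside a coset of $R$, and two cosets are joined either completely or not at all. Thus $c(f)=\E\,c(f^*)$. Moreover, $I_i(f^*)$ is half the proportion of pairs $(g,y)\in H\times Y_i$ with $f^*(g)\neq f^*(gy)$, so
\begin{equation}\label{eq:cut}
\frac{c(f)}{|H|}=mp\ \E\Big[\sum_iI_i(f^*)\Big].
\end{equation}

To prove (i), let $f=\one_A$, where we may assume that $A$ has density $v\leq\frac12$. The density $v^*$ of $\{f^*=1\}$ has mean $v$ and variance at most $mv/|H|$. If $v\leq\eta$, then by \eqref{eq:J},
\[ \E\,J(v^*)\geq\E[v^*(1-v^*)]\geq\big(1-\eta-m/|H|\big)\,v. \]
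If $v>\eta$, we use $\E\,J(v^*)\geq J(v)-\sqrt{m/|H|}$. So for large $n$ we have $\E\,J(v^*)\geq(1-2\eta)J(v)$ for all $A$. By \eqref{eq:cut} and Proposition \ref{prop:cyclic}(a),
\[ \frac{|\partial A|}{|M_n|}\geq(1-3\eta)\,mp\,J(v). \]
Together with \eqref{eq:hX}, this gives (i) when $3\eta\leq\eps$. It also shows, by Theorem \ref{thm:gap}, that $h(X)>0$ if $\eta<\frac13$.

To prove (ii), take $\rho=\rho_0/m$ and let $f$ label each vertex by its part. Every label of $f^*$ has probability at most $\rho_0$. By \eqref{eq:cut}, Proposition \ref{prop:cyclic}(b) and \eqref{eq:hX},
\[ \sum_j|\partial C_j|=2c(f)\geq2(1-\eta)\,h(X)\,|M_n|. \]
Choosing $\eta$ small and discarding finitely many $n$ finishes the proof. \qed

\end{document}
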